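\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\ctg}{\triangleleft}

\title{The Bukh--Conlon Conjecture for the Bukh--Conlon Trees\\ of Density Below $3/2$ or at Least $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Tur\'an number of the graph $T^t$, formed by gluing $t$ copies of a rooted tree $T$ along their roots. Bukh and Conlon (JEMS 2018) constructed a balanced rooted tree $T_{a,b}$ of every rational density $b/a>1$ and proved that $\ex(n,T_{a,b}^t)=\Omega(n^{2-a/b})$ for large $t$. They conjectured a matching upper bound for all balanced trees. For their own trees, the conjecture was known in a few special families and, by a recent theorem of Liu and Dai, when $b\ge 3a$.

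We prove it for $T_{a,b}$ whenever $b<3a/2$ or $b\ge 2a-1$. This includes all combs and every rational exponent in $(1,4/3]\cup[3/2,2)$. For the remaining trees we obtain the bound only when some $K_{2,s}$ is also forbidden.

Our main tool is a gluing procedure that cuts a flexible segment out of the tree, embeds the two remaining pieces by induction, and joins them again.
\end{abstract}

\section{Introduction}

The Tur\'an number $\ex(n,H)$ is the largest number of edges in an $n$-vertex graph with no copy of $H$. Its order of magnitude is unknown for most bipartite graphs. Many of the known cases come from powers of rooted trees. Let $T$ be a tree with an independent set of \emph{roots}. The power $T^t$ consists of $t$ copies of $T$ that share their roots and are otherwise disjoint. The \emph{density} $\rho$ of $T$ is its number of edges divided by its number of non-roots. The tree is \emph{balanced} if every set $S$ of non-roots meets at least $\rho|S|$ edges.

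Bukh and Conlon~\cite{BC} proved that every balanced tree satisfies
\begin{equation}\label{eq:lower}
\ex(n,T^t)=\Omega(n^{2-1/\rho})\qquad\text{for all sufficiently large }t,
\end{equation}
and conjectured that $\ex(n,T^t)=O(n^{2-1/\rho})$ for every $t$. To reach all rational exponents, they introduced the following balanced trees $T_{a,b}$, with $a$ non-roots and $b$ edges. Start with a path on $1,\dots,a$. Suppose that $a-1\le b\le 2a-2$, and put $i=b-a$. If $i\ge1$, attach one root leaf to each of the vertices
\[
1+\lfloor ja/i\rfloor\quad(0\le j<i)\qquad\text{and}\qquad a .
\]
If $i=0$, attach a root only to vertex $1$, and if $i=-1$, attach none. For $b\ge 2a-1$, the tree $T_{a,b}$ is obtained from $T_{a,b-a}$ by attaching one more root to every vertex of the path. We address the conjecture for these trees.

\smallskip
\emph{Does every power of $T_{a,b}$ have Tur\'an number $O(n^{2-a/b})$?}
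\smallskip

There are two reasons to single them out.

{\bf Rational exponents:} The trees $T_{a,b}$ were the original candidates for realizing every rational exponent by a single graph. That problem was solved in 2026 with a different, recursively defined family of graphs~\cite{RE}. The solution leaves the Tur\'an numbers of the original candidates open.

{\bf Few roots:} The non-roots of $T_{a,b}$ form an arbitrarily long path. Liu and Dai~\cite{LD} can handle such trees when every non-root has two adjacent roots. Below density $3-1/a$ some vertices have fewer, and at small densities most have none.

\subsection{Main Results}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $a<b$ be positive integers with $b<3a/2$ or $b\ge 2a-1$. Then $\ex(n,T_{a,b}^t)=O(n^{2-a/b})$ for every $t$. Consequently, $\ex(n,T_{a,b}^t)=\Theta(n^{2-a/b})$ for all sufficiently large $t$.
\end{theorem}

Liu and Dai~\cite{LD} obtained the exponents in $[5/3,2)$ from these trees. Theorem~\ref{thm:main} adds the ranges $(1,4/3]$ and $[3/2,5/3)$, as well as all the \emph{combs} $T_{a,2a-1}$.

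We do not settle the range $3a/2\le b\le 2a-2$. There we show that the only possible obstruction is a pair of vertices with many common neighbors.

\begin{theorem}\label{thm:window}
Let $3a/2\le b\le 2a-2$. Then $\ex(n,\{T_{a,b}^t,K_{2,s}\})=O(n^{2-a/b})$ for all $s$ and $t$.
\end{theorem}

\subsection{Main Ideas}

Take a random copy of $T$ in a graph with many more than $n^{2-1/\rho}$ edges. By counting, the roots do not determine the copy. However, they may determine part of it. All we learn is that \emph{some} segment $J$ of the path can move while its neighbors stay fixed. We call such a segment heavy.

\subsubsection{Gluing across a heavy segment}

Removing $J$ leaves at most two smaller trees. By induction, their powers appear almost everywhere in the graph. We fix one copy of $J$ and use its two end vertices as \emph{roots} for these powers. The vertices that have to be joined are then essentially random neighbors of the two ends. So a positive fraction of the pairs can be joined by many other copies of $J$.

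This plan can fail in two ways. The two ends of $J$ may coincide, although the roots have to be distinct. Or a vertex next to $J$ may have no root.

\subsubsection{Trees with many roots}

When $b\ge 2a-1$, only the first problem occurs, and $J$ is a single vertex. We use the freedom of that vertex to choose nearby roots in a correlated way. Such roots reveal less about the path, and this produces a longer segment that moves.

\subsubsection{Trees with few roots}

When a neighbor of $J$ has no root, we extend $J$ to the next rooted vertex by folding the extension back along the fixed copy. If there is no room to fold, then the graph has heavy paths that are short compared with the spacing of the roots. Two such paths with the same ends form a cycle. We show that this cycle can still move after three consecutive vertices are fixed. A chain of these cycles then yields a whole final segment of $T$ with distinct roots.

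\subsection{Related Work}

The case $a=1$ is the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST}, and the case $b=a+1$ is the bound of Faudree and Simonovits for theta graphs~\cite{FS}. Jiang, Ma and Yepremyan~\cite{JMY} treated double stars and the comb $T_{3,5}$, and Kang, Kim and Liu~\cite{KKL} treated the comb $T_{4,7}$. The conjecture is also known for various spiders and trees of height two~\cite{CJL,CJ,JJM,JLY}. The division of paths into heavy and light ones is standard in this area~\cite{CL,CJL}.

The closest work is that of Liu and Dai~\cite{LD}. We take three ideas from their paper: separating the vertices that can be predicted from the roots, packing powers of a smaller tree around a reference root, and sampling two roots jointly so that a likelihood cancels. They use the packing for a moving part with a single boundary vertex. We prove the versions that we need. Gluing at two boundaries, folding, and the chain of cycles are the additions that allow fewer roots.

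\subsection{Paper Organization}

Section~\ref{sec:glue} describes the gluing procedure. Sections~\ref{sec:dense} and~\ref{sec:sparse} apply it to trees with many and with few roots, and Section~\ref{sec:final} deduces the theorems. The longer proofs of lemmas are in the appendix.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Caterpillars}
A \emph{caterpillar} $T$ consists of a path, called its \emph{spine}, and $r_v\ge0$ root leaves attached to each spine vertex $v$. The vertex $v$ is \emph{rooted} if $r_v\ge1$. We always assume that both ends of the spine are rooted. A \emph{gap} is the distance between two consecutive rooted vertices.

Fix $\rho>1$. We call $T$ \emph{admissible} if every interval $J$ of the spine satisfies
\[
|J|-1+\sum_{v\in J}r_v\le\rho|J|.
\]
Intervals are non-empty. The \emph{boundary} of $J$ consists of the at most two spine vertices outside $J$ that are adjacent to it. We write $F_J$ for the tree formed by the edges that meet $J$. Its \emph{terminals} are the roots attached to $J$ and the boundary vertices. Deleting $J$ and its roots leaves one \emph{piece} for each boundary vertex.

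\paragraph*{Hosts}
A \emph{host} is a sequence of bipartite graphs $G$, with $n\to\infty$ vertices and all degrees in $[d,Kd]$, such that $K$ is constant and $np^\rho\to\infty$, where $p=d/n$. In particular $d\to\infty$. All asymptotic notation refers to this sequence, and ``whp'' means with probability tending to one. Every subsequence of a host is a host. We obtain hosts from the following form of a lemma of Erd\H{o}s and Simonovits.

\begin{lemma}[Jiang and Seiver~\cite{JS}]\label{lem:reg}
For $0<\varepsilon<1$ there are $K,\beta>0$ such that the following holds for $c\ge1$ and $N$ large in terms of $\varepsilon$. Every $N$-vertex graph with at least $cN^{1+\varepsilon}$ edges has a subgraph with $n\ge N^\beta$ vertices, at least $\frac25cn^{1+\varepsilon}$ edges, and maximum degree at most $K$ times its minimum degree.
\end{lemma}

Each tree comes with an arbitrary assignment of its two color classes to the two sides of $G$, which all homomorphisms and copies must respect. We say that $T$ is \emph{forced} if, for every $t$, every host has a member containing $T^t$.

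If $T$ is forced, then $T^t$-free subgraphs of the graphs in a host have $o(e(G))$ edges. Otherwise, along a subsequence, they have $\Omega(nd)$ edges. Repeatedly deleting vertices of degree below a small constant times $d$ would then leave a $T^t$-free host.

\paragraph*{Random homomorphisms}
For a tree $F$, let $\tau_F$ be the law of the branching random walk on $G$ (see~\cite{CKLL}). One vertex is mapped into its side with probability proportional to degree. Each further vertex is mapped to a uniform neighbor of the image of its parent. This law does not depend on the starting vertex. Each homomorphism has probability $\Theta(n^{-1}d^{-e(F)})$, and the result is injective whp.

\paragraph*{Contiguity and prediction}
For sequences of laws, write $\mu\ctg\nu$ if $\nu(E)\to0$ implies $\mu(E)\to0$ for every sequence of events $E$. This relation, called contiguity, is transitive. It is preserved by taking marginals and by extending both laws with the same conditional distribution. Conditioning on an event of probability $\Omega(1)$ gives a contiguous law.

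For random variables $U,V$, we write $\mu(V\mid U)$ for the conditional probability of the value that occurs. We write $O_P(1)$ for a quantity that is bounded in probability. We say that $V$ is \emph{unpredictable} from $U$ if $\max_f\Pr[V=f(U)]\to0$. This remains true after adding to $U$ any data that is conditionally independent of $V$ given $U$.

Let $A$ be a vertex determined by $U$. We call $V$ a \emph{near-uniform neighbor of $A$ given $U$} if the law of $(U,V)$ is contiguous to the law in which $V$ is replaced by a fresh uniform neighbor of $A$.

\begin{lemma}\label{lem:facts}
\begin{enumerate}
\item[(a)] $\mu\ctg\nu$ if and only if the likelihood ratio $\mu/\nu$ is $O_P(1)$ under $\mu$.
\item[(b)] If $\mu\ctg\nu$, then $\mu(V\mid U)/\nu(V\mid U)=O_P(1)$ under $\mu$. So the $\mu$-law of $(U,V)$ is contiguous to the law that draws $U$ from $\mu$ and then $V$ from $\nu(\cdot\mid U)$.
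\item[(c)] $V$ is unpredictable from $U$ under $\mu$ if and only if $\mu(V\mid U)\to0$ in probability. Unpredictability passes from $\nu$ to every $\mu\ctg\nu$.
\item[(d)] Let $V$ be a near-uniform neighbor of $A$ given $U$. Then $V$ is unpredictable from $U$. If $X$ and $O$ are determined by $U$, and $X$ is unpredictable from $(O,A)$, then $X$ is unpredictable from $(O,A,V)$.
\end{enumerate}
\end{lemma}

\section{The gluing procedure}\label{sec:glue}

We first make precise what it means for a segment to move.

\begin{definition}[Heavy]
A tree $F$ with terminals is \emph{heavy} in a host if, along a subsequence, there is a law $\mu\ctg\tau_F$ under which the image of each non-terminal is unpredictable from the images of the terminals. An interval $J$ is heavy if $F_J$ is. The terminals of a path are its two ends.
\end{definition}

By taking marginals, the path between two terminals of a heavy $F_J$ is heavy. Similarly, if a single spine vertex is heavy, then so is every spine vertex on the same side whose degree is no larger.

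\begin{lemma}\label{lem:split}
Suppose that a tuple $(X_v)_{v\in I}$ of fixed length is unpredictable, as a whole, from $O$. After passing to a subsequence and conditioning on an event of probability $\Omega(1)$, there is a non-empty $M\subseteq I$ such that $X_v$ is unpredictable from $O$ for $v\in M$, and $X_v$ is a function of $O$ for $v\notin M$.
\end{lemma}
\begin{proof}
Start with $M=I$. Suppose that some $v\in M$ has $\Pr[X_v=f(O)]=\Omega(1)$ along a subsequence. Condition on this event and remove $v$ from $M$. Repeat while possible. The whole tuple stays unpredictable, so $M$ never becomes empty.
\end{proof}

\begin{lemma}\label{lem:count}
In every host, every admissible caterpillar has a heavy interval.
\end{lemma}
\begin{proof}
Let $T$ have $m$ spine vertices, $R$ roots and $e=m-1+R\le\rho m$ edges. Under $\tau_T$, a function of the root images guesses the whole spine with probability at most
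\[
n^R\cdot O(n^{-1}d^{-e})=O(n^{-m}p^{-e})=O\big((np^\rho)^{-m}\big)=o(1).
\]
Apply Lemma~\ref{lem:split} and take a maximal interval in $M$. Its terminals are determined by the roots of $T$, so it is heavy.
\end{proof}

The next definition lists what we need in order to join the pieces. It allows roots that are not independent uniform neighbors.

\begin{definition}[Connector]
A \emph{connector} for an interval $J$ is a random homomorphism of $F_J$, defined along a subsequence of the host, together with a random neighbor $A_i$ of the image $Y_i$ of each boundary vertex. Write $W$ for the root images, $Y=(Y_i)$ and $A=(A_i)$. We require:
\begin{enumerate}
\item[(C1)] Whp the homomorphism is injective and the entries of $(W,A)$ are distinct.
\item[(C2)] The image of each vertex of $J$ is unpredictable from $(W,Y)$.
\item[(C3)] The law of $(W,A,Y)$ is contiguous to a law in which, given $(W,A)$, the $Y_i$ are independent uniform neighbors of the $A_i$. The law of each $A_i$ is contiguous to the uniform law on $V(G)$.
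\end{enumerate}
We call $T$ \emph{reducible} in a host if some interval, all of whose boundary vertices are rooted, has a connector.
\end{definition}

\begin{lemma}[Gluing]\label{lem:glue}
Suppose that $J$ has a connector in a host, its boundary vertices are rooted, and its pieces are forced. Then for every $t$ some member of the host contains $T^t$.
\end{lemma}

Heavy intervals give connectors, provided that there is enough room at their ends.

\begin{lemma}[Folding]\label{lem:fold}
Let $J$ be heavy, and let $k_i\ge0$ be an integer for each boundary vertex $y_i$. Suppose that:
\begin{enumerate}
\item $\sum_i(k_i+1)\le|J|$;
\item the $k_i$ vertices of $J$ nearest to $y_i$ are unrooted;
\item the first $k_i$ spine vertices outside $J$, starting at $y_i$, are unrooted.
\end{enumerate}
Then the interval obtained by adding the vertices in item 3 to $J$ has a connector.
\end{lemma}

Taking $k_i=0$ shows that a heavy interval has a connector, except possibly when it is a single interior vertex of the spine.

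The last tool concerns heavy paths. Let $\mu$ be a law witnessing that a path of length $\ell\ge2$ is heavy. Its \emph{cycle law} draws $(v_0,v_1,\dots,v_\ell)$ from $\mu$, and then draws $(v_0,v_1',\dots,v_{\ell-1}',v_\ell)$ independently from $\mu$ conditioned on the same ends.

\begin{lemma}\label{lem:cycle}
Under the cycle law, the $2\ell$ vertices are distinct whp. Each of them other than $v_0,v_1,v_1'$ is unpredictable from $(v_0,v_1,v_1')$.
\end{lemma}

\section{Reducing trees with many roots}\label{sec:dense}

Call a caterpillar \emph{dense} if one of the following holds:
\begin{itemize}
\item $r_v\ge2$ for every spine vertex;
\item $r_v\in\{1,2\}$ for every spine vertex, and the sequence $(r_v)$ does not contain both two consecutive ones and two consecutive twos.
\end{itemize}
Every piece of a dense caterpillar is dense. The following two lemmas enlarge a heavy vertex.

\begin{lemma}\label{lem:two}
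Let $T$ be admissible, and let $u$ be a heavy interior spine vertex whose successor $y$ has $r_y\ge2$. If no interval lying entirely after $u$ is heavy, then some interval starting at $u$ has a connector.
\end{lemma}

\begin{lemma}\label{lem:end}
Let $u$ be a rooted heavy interior spine vertex whose successor $y$ is the last spine vertex and has $r_y=1$. Then $\{u,y\}$ has a connector.
\end{lemma}

\begin{lemma}\label{lem:dense}
Every admissible dense caterpillar is reducible in every host.
\end{lemma}
\begin{proof}
All spine vertices are rooted, so any connector will do. By Lemma~\ref{lem:fold}, we may assume that every heavy interval is a single interior vertex. By Lemma~\ref{lem:count} there is one. Let $u$ be the last, and let $y$ be its successor. By Lemmas~\ref{lem:two} and~\ref{lem:end}, we may assume that $r_y=1$ and that $y$ is not last. In particular, all $r_v$ lie in $\{1,2\}$.

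The later spine vertices on the side of $u$ are not heavy, so their degrees exceed $\deg(u)\ge3$. There is at least one such vertex. Hence $r_u=1$, and each of these vertices is interior and has two roots. The last spine vertex therefore follows a vertex with two roots. Since $r_u=r_y=1$, there are no consecutive twos. So the last vertex has one root and degree two.

A vertex with two roots forces $\rho\ge2$. The star with two roots is then admissible, and it is heavy by Lemma~\ref{lem:count}. Thus the last spine vertex is heavy, contrary to our assumption.
\end{proof}

\section{Reducing trees with few roots}\label{sec:sparse}

Call a caterpillar \emph{sparse} if all $r_v\le1$, all gaps are at least two, and any two gaps differ by at most one. If an interval has rooted boundary, then its pieces are again sparse. The following lemma deals with heavy paths that are too short for folding.

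\begin{lemma}\label{lem:chain}
Suppose that a path of length $\ell\ge2$ is heavy in a host. Then every caterpillar with all $r_v\le1$ and all gaps at least $2\ell-2$ is reducible in that host.
\end{lemma}

\begin{lemma}\label{lem:sparse}
Every admissible sparse caterpillar is reducible in every host.
\end{lemma}
\begin{proof}
Suppose first that a path of length $\ell\ge2$ is heavy and that some gap is at least $2\ell-3$. If no gap equals $2\ell-3$, then all gaps are at least $2\ell-2$, and Lemma~\ref{lem:chain} applies.

If a gap equals $2\ell-3$, then $\ell\ge3$. Place the heavy path inside this gap, leaving $k_1$ edges before it and $k_2=\ell-3-k_1$ after it. We can match the sides by choosing $k_1\in\{0,1\}$ when $\ell\ge4$, and by reversing the path if necessary when $\ell=3$. Its interior is a heavy interval with $\ell-1=(k_1+1)+(k_2+1)$ vertices. Lemma~\ref{lem:fold} gives a connector with rooted boundary.

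We may now assume that
\begin{equation}\label{eq:long}
\text{every gap is at most $2\ell-4$ whenever a path of length $\ell\ge2$ is heavy.}
\end{equation}
Take a heavy interval $J$. Let $k_i$ be the distance from its boundary vertex $y_i$ to the first rooted vertex in the direction away from $J$, so that $k_i=0$ if $y_i$ is rooted. It suffices to check items 1 and 2 of Lemma~\ref{lem:fold}.

If $J$ has no rooted vertex, then $F_J$ is a heavy path of length $\ell=|J|+1$ in a gap of length $k_1+\ell+k_2$. By \eqref{eq:long}, $k_1+k_2\le\ell-4$, as required.

Otherwise let $j_i$ be the distance from $y_i$ to the nearest rooted vertex of $J$. The path from $y_i$ to the root of that vertex is heavy and has length $j_i+1$. Since $k_i+j_i$ is a gap, \eqref{eq:long} gives $k_i+1<j_i$. So the $k_i+1$ vertices of $J$ nearest to $y_i$ come before any rooted vertex of $J$. Both items follow.
\end{proof}

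\section{Embedding the Bukh--Conlon trees}\label{sec:final}

It remains to place the trees $T_{a,b}$ in these classes.

\begin{lemma}\label{lem:shape}
Let $a<b$ and $\rho=b/a$. Then $T_{a,b}$ is an admissible caterpillar. It is sparse if $b<3a/2$ and dense if $b\ge2a-1$. In the remaining range, all its gaps are at most two.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\rho=b/a$. We show by induction on the length of the spine that every admissible dense or sparse caterpillar is forced. In any host, it is reducible by Lemma~\ref{lem:dense} or Lemma~\ref{lem:sparse}. The pieces, if there are any, are shorter admissible caterpillars of the same class. So Lemma~\ref{lem:glue} applies. By Lemma~\ref{lem:shape}, $T_{a,b}$ is forced.

Suppose that $\ex(N,T_{a,b}^t)/N^{2-a/b}$ is unbounded. Take extremal graphs along which this ratio tends to infinity, and pass to bipartite subgraphs with at least half the edges. Lemma~\ref{lem:reg}, with $\varepsilon=1-1/\rho$ and $c\to\infty$, gives a $T_{a,b}^t$-free host. This is a contradiction. The lower bound is \eqref{eq:lower}.
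\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Consider only $K_{2,s}$-free hosts. Lemma~\ref{lem:glue} remains valid, because its proof applies the hypothesis on the pieces only to subgraphs of the given host. In such a host, the middle of a path of length two can be guessed from its ends with probability at least $1/s$. So this path is not heavy.

Let $T$ be admissible with all gaps at most two, and let $J$ be a heavy interval. No vertex of $J$ is adjacent to two terminals. Hence $J$ is not a single interior vertex. Its boundary vertices are rooted, since the neighbor in $J$ of an unrooted boundary vertex would have a root. By Lemma~\ref{lem:fold}, $T$ is reducible. The induction and the regularization are as before.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:facts}}

(a) Let $L=\mu/\nu$. We have $\nu(L>C)\le1/C$, so contiguity gives $\mu(L>C)\to0$ whenever $C\to\infty$. Conversely, $\mu(E)\le C\nu(E)+\mu(L>C)$.

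(b) The conditional ratio is the likelihood ratio of $(U,V)$ divided by that of $U$. The first is $O_P(1)$ by (a). The second is below $\varepsilon$ with $\mu$-probability at most $\varepsilon$. The last assertion follows from (a).

(c) We have $\Pr[V=f(U)]\le\varepsilon+\Pr[\mu(V\mid U)>\varepsilon]$. Conversely, guessing the most likely value succeeds with probability at least $\varepsilon\Pr[\mu(V\mid U)>\varepsilon]$. The transfer from $\nu$ to $\mu$ is the definition of contiguity, applied to the events $V=f(U)$.

(d) Both statements hold for a fresh uniform neighbor of $A$, and they transfer by (c).\qed

\section{Proofs of Section~\ref{sec:glue}}

\subsection{Proof of Lemma~\ref{lem:glue}}

Call a value of $(W,Y)$ \emph{good} if it extends to $L$ injective homomorphisms of $F_J$ whose images of $J$ are pairwise disjoint. For fixed $L$, draw $L$ conditionally independent copies of the connector given $(W,Y)$. By (C1) and (C2), they have this property whp. We may therefore let $L\to\infty$ slowly, with $(W,Y)$ still good whp. If $J$ has no boundary, this already gives $T^t$.

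Otherwise let $\nu$ be the law that draws $(W,A)$ from the connector, and then draws the $Y_i$ as independent uniform neighbors of the $A_i$. By (C3) and Lemma~\ref{lem:facts}(b), the law of $(W,A,Y)$ in the connector is contiguous to $\nu$. So, along a subsequence, with $\nu$-probability $\Omega(1)$ the tuple $(W,Y)$ is good and all entries of $(W,A,Y)$ are distinct.

Color the vertices of $G$ independently with colors $0,1,2$. By averaging, we can fix a coloring and a constant $c>0$ such that the following event $E$ has $\nu$-probability at least $2c$:
\begin{itemize}
\item $(W,Y)$ is good;
\item all entries of $W$ have color $0$;
\item $A_i$ and $Y_i$ have color $i$.
\end{itemize}

Put $N=\lceil t/c\rceil$. Let $C_i$ be the piece containing the boundary vertex $y_i$, and fix one root attached to $y_i$. In a copy of $C_i^N$, call the $N$ edges at this root its \emph{star}. Inside color class $i$, choose a maximal family of copies of $C_i^N$ with pairwise edge-disjoint stars. The edges of that color class that lie in none of these stars form a $C_i^N$-free graph. Since $C_i$ is forced, there are $o(e(G))$ of them.

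The $\nu$-law of the edge $A_iY_i$ is contiguous to the uniform law on edges. So with probability at least $c$, the event $E$ holds and each $A_iY_i$ lies in a chosen star. As copies respect the sides, this star has center $A_i$. Given $W$, $A$ and these stars, the $Y_i$ are independent and uniform among the $N$ leaves of their stars. We can therefore fix $W$, of color $0$, and one star for each $i$, such that at least a $c$-fraction of the choices of $Y$ are good.

Among these choices there are $t$ that use distinct leaves. With one boundary vertex this is clear. With two, the good pairs form a bipartite graph with parts of size $N$ and at least $cN^2$ edges. It has a matching of size at least $cN$ by K\H{o}nig's theorem.

The chosen copies of $C_i^N$ and the entries of $W$ are disjoint, because their colors differ. For each of the $t$ good choices in turn, pick an image of $J$ that avoids all vertices used so far. This is possible since $L\to\infty$. The result contains $T^t$.\qed

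\subsection{Proof of Lemma~\ref{lem:fold}}

Let $X$ have a law witnessing that $J$ is heavy, and let $X'$ be a conditionally independent copy given the terminals. Put $z_{i,0}=y_i$, and let $z_{i,1},\dots,z_{i,k_i+1}$ be the next vertices in the direction of $J$. By item 1, the lists for different $i$ are disjoint.

Map $J$ and its roots by $X'$. For $0\le j\le k_i$, map the spine vertex that lies $j$ steps from $y_i$, away from $J$, to $X(z_{i,j})$. This defines a homomorphism for the enlarged interval, with $Y_i=X(z_{i,k_i})$. Put $A_i=X(z_{i,k_i+1})$.

Both $X$ and $X'$ are injective whp, and $X'(v)$ is unpredictable from all of $X$ for each $v\in J$. This proves (C1), and (C2) for the vertices of $J$.

For the other conditions, suppose first that $X$ has law $\tau_{F_J}$. By item 2, given $(W,A)$, the sequences $A_i,X(z_{i,k_i}),\dots,X(z_{i,0})$ are independent random walks. So the $Y_i$ are independent uniform neighbors of the $A_i$, and $X(z_{i,j})$ is unpredictable from $(W,Y)$ for $j<k_i$. Also, each $A_i$ has probability $O(1/n)$ of being any given vertex. Contiguity gives (C3) and the rest of (C2) for the actual law.\qed

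\subsection{Proof of Lemma~\ref{lem:cycle}}

Each path is injective whp, and each interior vertex of one path is unpredictable from the other path. This proves distinctness.

By symmetry it suffices to treat $v_j$ with $2\le j\le\ell$. Let $E$ be the event
\[
\mu(v_j\mid v_0,v_1)\le C/d\qquad\text{and}\qquad\mu(v_1'\mid v_0,v_\ell)\le C^{-2}.
\]
By Lemma~\ref{lem:facts}(b) and (c), the limit superior of $1-\Pr[E]$ tends to zero as $C\to\infty$. Fix a function $f$ and condition on $(v_0,v_1)$. For each neighbor $z$ of $v_0$, the probability that $E$ holds, $v_j=f(v_0,v_1,z)$ and $v_1'=z$ is at most $(C/d)\cdot C^{-2}$. There are at most $Kd$ choices of $z$. Hence
\[
\Pr[v_j=f(v_0,v_1,v_1')]\le K/C+1-\Pr[E].
\]
Letting $C\to\infty$ completes the proof.\qed

\section{Proofs of Section~\ref{sec:dense}}

In both proofs, $\mu$ is a law witnessing that $u$ is heavy, and we use $u$ and $y$ also for their random images.

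\subsection{Proof of Lemma~\ref{lem:two}}

Let $Z$ list the images of the neighbors of $u$ other than $y$. Let $C$ be the piece after $u$. Suppose that it has $m$ spine vertices, $R$ roots and $e=m-1+R\le\rho m$ edges. Draw $(u,y,Z)$ from $\mu$. Then, using only $y$ and fresh randomness, do the following.
\begin{enumerate}
\item Extend $y$ by a branching random walk to all of $C$, except for two roots of $y$. Write $X$ for the image of the spine of $C$.
\item Draw $Z'$ from the conditional law of $Z$ given $y$.
\item Draw $x,x'$ independently from the conditional law of $u$ given the values $y,Z'$ of its neighbors. Use them as the two remaining roots of $y$.
\end{enumerate}
Since $u$ is heavy, $x\ne x'$ whp. Each of $x,x'$ is a near-uniform neighbor of $y$ given $(u,y,Z)$ and the outcome of step 1. So all vertices in the image of the tree are distinct whp. Let $O$ consist of $Z$, $Z'$ and the images of all roots of $C$.

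\paragraph*{The spine is unpredictable.}
Given $y$, the tuples $Z$ and $Z'$ are independent with the same law. So the event $E$ that
\[
\frac{\mu(Z\mid y)}{\mu(Z)}\le\frac{\mu(Z'\mid y)}{\mu(Z')}
\]
has probability at least $1/2$. The triple $(x,y,Z')$ has law $\mu$. By Lemma~\ref{lem:facts}(b), $\mu(y\mid x,Z')=O_P(1/d)$. Also $1/\mu(y)=O_P(n)$, since $y$ takes at most $n$ values. By Bayes' rule,
\[
\mu(x,Z'\mid y)=O_P(p^{-1})\,\mu(x,Z'),
\]
and the same holds for $x'$. On $E$, the conditional probability of $(Z,Z',x,x')$ given $y$ is therefore
\[
\mu(Z\mid y)\,\frac{\mu(x,Z'\mid y)\,\mu(x',Z'\mid y)}{\mu(Z'\mid y)}
\le O_P(p^{-2})\cdot\mu(Z)\,\frac{\mu(x,Z')\,\mu(x',Z')}{\mu(Z')}.
\]
The expression multiplying $O_P(p^{-2})$ is a probability distribution on $(Z,Z',x,x')$.

Each other root has conditional probability at most $p^{-1}/n$, and the value of $X$ has probability $O_P(n^{-1}d^{-(m-1)})$. So there is a probability distribution $q$ such that, on $E$, the value of $(X,O)$ has probability $O_P(n^{-m}p^{-e})\,q(O)$.

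Since $n^{-m}p^{-e}\to0$, there is $\varepsilon=o(1)$ such that this probability is at most $\varepsilon q(O)$ on $E$, outside an event of probability $o(1)$. Summing over the values of $O$ gives $\Pr[E,\ X=f(O)]\le\varepsilon+o(1)$ for every $f$. Thus, conditioned on $E$, the tuple $X$ is unpredictable from $O$.

\paragraph*{The connector.}
Apply Lemma~\ref{lem:split} to obtain a non-empty set $M$ of spine vertices of $C$. Let $J'$ be a maximal interval in $M$. If $y\notin J'$, then the image of $F_{J'}$ has a law contiguous to the branching random walk, and its terminals are determined by $O$. So $J'$ is heavy, contrary to the hypothesis. Hence $M$ is an interval starting at $y$.

Put $J=\{u\}\cup M$, and let $A_i$ be the image of the end of $J$ adjacent to the $i$th boundary vertex. The two ends are different, so (C1) holds. The images of $M$ are unpredictable from $O$, which determines the terminals of $F_J$. Before any conditioning, $u$ is unpredictable from $(y,Z)$ together with everything drawn in steps 1--3. Contiguity gives (C2).

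Before conditioning, the predecessor of $u$ is a near-uniform neighbor of $u$ given all other data, by Lemma~\ref{lem:facts}(b). The boundary vertex after $J$, if there is one, is a uniform neighbor of the last vertex of $J$ given the rest of $F_J$. The law of the spine is contiguous to a random walk. So (C3) holds, and it is preserved by the conditioning.\qed

\subsection{Proof of Lemma~\ref{lem:end}}

Draw the star at $u$ from $\mu$, and let $w$ be the image of one of its roots. Draw $x$ independently from the conditional law of $u$ given $(w,y)$. Use $x$ as the root of $y$, and put $A_1=u$.

The marginal law of $(w,u,y)$ witnesses a heavy path, and $(w,u,y,x)$ has its cycle law. So $x$ is unpredictable from the star, which gives (C1). By Lemma~\ref{lem:cycle}, $y$ is unpredictable from $(w,u,x)$.

Reveal the other neighbors of $u$ one at a time, with the boundary vertex last. By Lemma~\ref{lem:facts}(b), each is a near-uniform neighbor of $u$ given $(w,u,y,x)$ and those already revealed. This gives (C3). By Lemma~\ref{lem:facts}(d), $y$ stays unpredictable. Finally, $u$ is unpredictable from its neighbors in the star, and $x$ is conditionally independent of $u$ given these neighbors. This proves (C2).\qed

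\section{Proof of Lemma~\ref{lem:chain}}

Let $\mu$ be a law on $(v_0,\dots,v_\ell)$ witnessing heaviness. Call the side of $v_0$ \emph{even} and the other side \emph{odd}. A \emph{tail} is a random path with the marginal law of $(v_1,\dots,v_\ell)$. A \emph{link} is a path drawn from $\mu$ conditioned on its ends. Every draw below is independent of the past, given the values on which it is conditioned.

Let $y$ be the last rooted vertex on the even side, not counting the final spine vertex. Let $J$ be the part of the spine after $y$. If there is no such $y$, extend the spine backwards by a gap of $2\ell-2$ or $2\ell-1$ to create one. In that case, restricting the connector below to the original tree gives a connector for its whole spine.

All rooted vertices of $J$, except possibly the last, are odd. We build the image of $J$ as a walk.

\subsection{Starting the walk}

Draw two paths from the cycle law, and put $A=v_1$ and $h=v_1'$. Draw $Y$ from the conditional law of $v_0$ given the first tail $(v_1,\dots,v_\ell)$. Then draw a link from $Y$ to $v_\ell$. The walk starts at $Y$ and follows this link for $\ell$ steps.

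We maintain a \emph{current tail}, which runs from $h$ to the present end $s$ of the walk. It is \emph{fresh} if the walk has not used its interior vertices. Initially it is the tail of the second path, which is fresh.

\subsection{Continuing the walk}

We use four moves.
\begin{description}
\item[Loop.] Draw $w$ from the conditional law of $v_0$ given the current tail. Draw a link from $w$ to $s$, and let $u$ be its vertex adjacent to $w$. Walk along it from $s$ to $u$, which takes $\ell-1$ steps. The two paths from $w$ to $s$ have the cycle law. Draw a new pair from the cycle law conditioned on $(v_0,v_1,v_1')=(w,h,u)$. Walk along its second path from $u$ to the end, which takes another $\ell-1$ steps. The tail of its first path becomes the current tail, and it is fresh. The middle vertex $u$ is odd, and $w$ can serve as its root.
\item[Turn.] Suppose that the tail is fresh and $0\le k\le\ell-2$. Walk back $k$ steps along it. Redraw its last $k$ vertices given the others, and walk forward along the new tail. This takes $2k$ steps and does not visit $h$.
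\item[Short finish.] Suppose that the tail is fresh. Walk back $\ell-2$ steps along it. The walk ends at an even vertex, with $h$ as its root.
\item[Long finish.] Draw a vertex from the conditional law of $v_0$ given the current tail, and walk to it from $s$ along a new link. This takes $\ell$ steps. The walk ends at an even vertex, with $h$ as its root.
\end{description}
Loops and turns preserve the law of the current tail. So every link has law $\mu$, and every pair drawn in a loop has the cycle law.

Every non-negative even integer has the form $q(2\ell-2)+2k$ with $q\ge0$ and $0\le k\le\ell-2$. From a fresh tail we can therefore spend any even number of steps, using $q$ loops and one turn, before the next loop or a long finish. The roots offered by these $q$ loops are discarded.

Each gap $\gamma\ge2\ell-2$ is realized as follows. Its parity is determined by the sides of its ends.
\begin{itemize}
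\item From $y$ to an odd vertex, $\gamma\ge2\ell-1$. Use the initial link, $\gamma-(2\ell-1)$ further steps, and the first half of a loop.
\item Between two odd vertices, use the second half of a loop, $\gamma-(2\ell-2)$ further steps, and the first half of a loop.
\item From an odd vertex to an even final vertex, $\gamma\ge2\ell-1$. Use the second half of a loop, $\gamma-(2\ell-1)$ further steps, and a long finish.
\item From $y$ to an even final vertex, use the initial link. If $\gamma=2\ell-2$, follow it by a short finish. Otherwise use $\gamma-2\ell$ further steps and a long finish.
\end{itemize}
If the final vertex is odd, stop in the middle of its loop. We obtain a homomorphism of $F_J$ in which $h$ is used as a root at most once.

\subsection{Checking the conditions}

After the initial cycle, every newly drawn vertex is unpredictable from all earlier draws. For the interior of a link this is heaviness. For a redrawn cycle it is Lemma~\ref{lem:cycle}. For a turn, and for a copy of $v_0$ given a tail, it follows from contiguity to the random walk. The vertices within each draw are distinct whp. So all drawn vertices are distinct whp. The homomorphism uses each of them at most once and does not use $A$. This proves (C1).

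The terminals are among $Y$, $h$ and the vertices $w$ of the loops. Consider a vertex of the walk other than $Y$. When it is drawn, it is unpredictable from $A$, $h$ and the terminals drawn earlier. For vertices of the initial cycle, this is Lemma~\ref{lem:cycle}. By Lemma~\ref{lem:facts}(b), each terminal drawn later is a near-uniform neighbor of $A$ or of $h$ given the whole past. By Lemma~\ref{lem:facts}(d), adding these terminals one at a time preserves unpredictability. This proves (C2).

Finally, $Y$ is a near-uniform neighbor of $A$ given the first tail, and it is conditionally independent of all the roots given that tail. The law of $A=v_1$ is contiguous to the uniform law. This proves (C3).\qed

\section{Proof of Lemma~\ref{lem:shape}}

First let $a-1\le b\le2a-2$ and $i=b-a$. For $i\le0$ the inequalities defining admissibility are immediate. For $i\ge1$, put $p_j=1+\lfloor ja/i\rfloor$. The rooted vertices are $p_0,\dots,p_{i-1}$ and $a=p_i-1$.

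Consider an interval with $m$ vertices, of which $k+1\ge1$ are rooted. If it contains $a$, then $m\ge p_i-p_{i-k}=\lceil ka/i\rceil$. Otherwise $m\ge\lfloor ka/i\rfloor+1$. In both cases $k\le mi/a$, so $(m-1)+(k+1)\le mb/a$. Intervals without rooted vertices satisfy the inequality trivially. Attaching a root to every spine vertex adds $m$ to both sides. This proves admissibility for all $b>a$.

For $i\ge1$, the last gap is $\lceil a/i\rceil-1$, and every other gap is $\lfloor a/i\rfloor$ or $\lceil a/i\rceil$. So the gaps differ by at most one. They are all at least two if $a/i>2$, that is, if $b<3a/2$. Otherwise they are all at most two.

Now let $b\ge2a-1$. If $b\ge3a-1$, then every spine vertex has at least two roots. Otherwise each has one or two, and those with two are the rooted vertices of $T_{a,b-a}$. If there is at most one of them, or if their gaps are all at least two, then there are no consecutive twos. In the remaining case they include both ends and their gaps are at most two, so there are no consecutive ones. Thus $T_{a,b}$ is dense.\qed

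\end{document}
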